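\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tv}{\mathbf{d}}
\newcommand{\Def}{\mathscr{D}}
\newcommand{\Lop}{\mathscr{L}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\1}{\mathbf{1}}

\title[Geodesic paths and cutoff]{Geodesic Paths and Cutoff on Anosov Manifolds and their Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the position of a particle following a random geodesic exhibits cutoff on every closed Anosov manifold, hence on every closed manifold of variable negative curvature. If the particle starts in a ball of radius $\eps$, the total variation distance to equilibrium falls from $1$ to $0$ at time $h^{-1}\log(1/\eps)$, where $h$ is the entropy of the Liouville measure. The profile is Gaussian unless this measure has maximal entropy, in which case the window is bounded. On strongly convergent covers of degree $N$, such as random covers of a surface, cutoff occurs at time $h^{-1}\log(N/\eps)$. Cutoff for geodesic paths was obtained in constant curvature in \cite{BM} by spectral methods. We use instead the regularity of averages along the geodesic flow, following an idea of \cite{CGLT}.
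\end{abstract}

\maketitle

\section{Introduction}

A family of random processes displays the \emph{cutoff phenomenon} when its distance to equilibrium stays almost maximal for a long time, then collapses during a much shorter period. The phenomenon was discovered in card shuffling \cite{DS,AD}. Establishing it is usually delicate, because the mixing time has to be computed with its exact leading constant.

We study it for the \emph{geodesic path}: a particle is placed at random in a small ball of a closed Riemannian manifold, receives a uniformly distributed direction, and then moves freely at unit speed. No randomness is added afterwards. In phase space, the total variation distance to equilibrium is therefore constant in time, and only the position of the particle can become uniform. If the curvature is negative it does, and the question is the following: \emph{does the geodesic path exhibit cutoff in variable negative curvature, and at what time?}

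Lubetzky and Peres \cite{LP} proved cutoff on all Ramanujan graphs. Golubev and Kamber \cite{GK} carried their method over to random walks on large hyperbolic surfaces with optimal spectral gap. Bordenave and Mathien \cite{BM} treated hyperbolic manifolds of any dimension, and proved cutoff for the geodesic path with localized initial position on any fixed closed hyperbolic manifold. These results on manifolds rest on the fact that spherical means are explicit functions of the Laplacian. This fails when the curvature varies, and to our knowledge the question has remained open on every such manifold. The exponential mixing of the geodesic flow \cite{Li} gives the order of magnitude of the mixing time but not the constant. We answer the question here for all Anosov metrics.

\subsection{Main result}

In the whole paper, $(M,g)$ is a smooth closed connected Riemannian manifold of dimension $n\geqslant2$ which is \emph{Anosov}, meaning that its geodesic flow $\phi_t$ on the unit tangent bundle $\pi:SM\to M$ is Anosov. Negatively curved manifolds are examples. We write $\mathrm L$ for the Liouville probability measure and $h>0$ for its entropy. We fix a small $\eps_0\in(0,1)$, less than the injectivity radius.

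Let $M'$ be a connected Riemannian cover of $M$ of finite degree, possibly $M$ itself. Given $x\in M'$ and $0<\eps\leqslant\eps_0$, pick a unit vector $v$ according to the Liouville measure conditioned on $\pi(v)\in B(x,\eps)$. Set $Y_t=\pi(\phi_tv)$ and
\begin{equation}\label{eq:tv}
\tv(t):=\sup_{E\subset M'}\Big|\PP(Y_t\in E)-\frac{|E|}{|M'|}\Big|,
\end{equation}
where $|\cdot|$ is the Riemannian volume.

\begin{thm}\label{thm:main}
Take $M'=M$, fix $x\in M$, and put $L=\log(1/\eps)$. As $\eps\to0$, the following holds.
\begin{enumerate}[label=\emph{(\roman*)}]
\item There is cutoff at time $L/h$: for every $\eta\in(0,1)$,
\[
\tv\big((1-\eta)L/h\big)\to1,\qquad \tv\big((1+\eta)L/h\big)\to0 .
\]
\item If $\mathrm L$ is not the measure of maximal entropy, there is $\sigma>0$ such that for every $s\in\R$,
\[
\tv\Big(\frac Lh+s\,\frac{\sigma\sqrt L}{h^{3/2}}\Big)\to\frac1{\sqrt{2\pi}}\int_s^{\infty}e^{-u^2/2}\,\dd u .
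\]
\item If $\mathrm L$ is the measure of maximal entropy, the window is bounded: there is $C>0$ such that for every $s>0$,
\[
\liminf\tv(L/h-s)\geqslant1-Ce^{-hs},\qquad\limsup\tv(L/h+s)\leqslant Ce^{-hs/2}.
\]
\end{enumerate}
\end{thm}

The number $\sigma^2$ is the variance of the unstable Jacobian, see \S\ref{ss:limit}. We make two comments.

First, the area of a wave front grows at the rate of the topological entropy, so one might expect the latter to govern the mixing time. In case (ii) it does not: most of the area is carried by directions of negligible probability.

Second, by a theorem of Katok \cite{Ka}, case (iii) occurs on a negatively curved surface only if the curvature is constant. \emph{The width of the window thus detects constant curvature.} In higher dimension, Katok's entropy conjecture is equivalent to the statement that a negatively curved manifold with bounded window is locally symmetric. The closest analogue of (ii) that we know is the Gaussian profile found by Ben-Hamou and Salez \cite{BS} for the non-backtracking walk on random graphs with prescribed degrees. There, the randomness of the graph is an essential tool.

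\subsection{A non-asymptotic estimate}

Let $\nu_x$ be the uniform probability measure on $S_xM$. Let $J_t(v)$ be the Jacobian at $v\in S_xM$ of the map $v\mapsto\exp_x(tv)$, from $\nu_x$ to the area measure of the wave front. Theorem \ref{thm:main} will follow from the next statement, which says that $\tv(t)$ is essentially the probability that $\eps J_t<1$.

\begin{thm}\label{thm:fixed}
Take $M'=M$. There are $C,c>0$ such that for all $x\in M$, $\eps\leqslant\eps_0$, $t\geqslant3$ and $K\in\R$,
\begin{align*}
\tv(t)&\geqslant\nu_x\{\eps J_t\leqslant e^{-K}\}-C\big(e^{-K}+\eps^{1/2}\big),\\
\tv(t)&\leqslant\nu_x\{\eps J_t\leqslant e^{K}\}+C\big(e^{-K/2}+e^{-ct}+\eps^{1/2}\big).
\end{align*}
\end{thm}

\subsection{Applications to large covers}

The other regime considered in \cite{GK,BM} is that of large volume. Let $\Gamma=\pi_1(M)$, and let $M_j$ be the covers associated with subgroups $\Gamma_j\subset\Gamma$ of index $N_j\to\infty$. Let $\rho_j$ be the permutation representation on $\C^{\Gamma/\Gamma_j}$, let $V_j$ be the subspace of vectors with zero sum, and let $\rho_{\rm reg}$ be the regular representation on $\ell^2(\Gamma)$. We assume the upper bound in the definition of \emph{strong convergence}:
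\begin{equation}\label{eq:strong}
\limsup_{j\to\infty}\big\|\rho_j(z)|_{V_j}\big\|_{\ell^2\to\ell^2}\leqslant\|\rho_{\rm reg}(z)\|,\qquad z\in\C[\Gamma].
\end{equation}
This is the usual substitute for the Ramanujan property in variable curvature, see \cite{HMN}.

\begin{thm}\label{thm:covers}
Assume \eqref{eq:strong} and let $\eta\in(0,1)$. If $j$ is large enough, then for $M'=M_j$, all $x\in M_j$ and all $\eps\leqslant\eps_0$, setting $t_*=h^{-1}\log(N_j/\eps)$,
\[
\tv(t)\geqslant1-\eta\ \text{ for }0\leqslant t\leqslant(1-\eta)t_*,\qquad
\tv(t)\leqslant\eta\ \text{ for }t\geqslant(1+\eta)t_* .
\]
\end{thm}

No relation between $\eps$ and $N_j$ is required. For surfaces, the theorem applies to most covers.

\begin{cor}\label{cor:random}
Let $M$ be an orientable Anosov surface, let $\eta\in(0,1)$, and let $M'$ be the cover of degree $N$ given by a uniformly random homomorphism from $\Gamma$ to the symmetric group on $N$ letters. With probability tending to $1$ as $N\to\infty$, the cover is connected and satisfies the conclusion of Theorem \ref{thm:covers}.
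\end{cor}

We do not determine the window in Theorem \ref{thm:covers}, nor the profile in Theorem \ref{thm:main}(iii).

\subsection{Structure of the paper}

Our starting point is the work of Chaubet, Guedes Bonthonneau, Lefeuvre and Tzou \cite[\S3.3]{CGLT} on geodesic L\'evy flights. They express the long jumps of the process through the operator
\begin{equation}\label{eq:Ra}
\pi_*R_a\pi^*,\qquad R_af=\int a(r)\,f\circ\phi_r\,\dd r,
\end{equation}
and prove that it is smoothing for suitable smooth weights $a$. Their reason is that derivatives along weak stable leaves remain bounded for all times, and that these leaves are transverse to the fibres of $\pi$, so that one can integrate by parts along them. The law of $Y_t$ is close to the kernel of such an operator, but with a weight concentrated on an exponentially short interval. We apply their mechanism to the $L^2$ norm of this kernel, where the angle between two large spheres replaces the smoothness of $a$.

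Second moment arguments based on transversality are familiar from \cite{Ts,LL}, and Lemma \ref{lem:yomdin} uses polynomial approximation in the manner of \cite{Yo}. For covers, the combination of strong convergence with the rapid decay property to reach an entropic time is due to Bordenave and Lacoin \cite{BL}, for Markov chains. Strong convergence was used for twisted transfer operators in \cite{CMN}.

Section \ref{sec:prelim} collects the geometric and ergodic facts we need. In \S\ref{sec:avg} we study \eqref{eq:Ra} for weights of fixed width, on $M$ and on its covers. In \S\ref{sec:cutoff} we state an estimate which passes from fixed to exponentially small width, and deduce the theorems. That estimate is proved in \S\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Unless otherwise stated, the constants $C,c>0$ depend only on $(M,g)$ and may change from line to line. We write $A\asymp B$ if $cB\leqslant A\leqslant CB$.

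\subsection{Anosov manifolds}

Let $X$ be the generator of $\phi_t$. By assumption there is an invariant splitting $TSM=\R X\oplus E_s\oplus E_u$ and $\kappa>0$ such that $\|\dd\phi_t|_{E_s}\|+\|\dd\phi_{-t}|_{E_u}\|\leqslant Ce^{-\kappa t}$ for $t\geqslant0$. Then $M$ has no conjugate points, and the vertical bundle $\ker\dd\pi$ is transverse to $\R X\oplus E_s$ \cite{Kl,Eb}.

On the universal cover $\tM$, the distance $d$ is thus smooth off the diagonal. We write $c_v(r)=\pi(\phi_rv)$, and $c_{x,y}$ for the unit speed geodesic from $x$ through $y$. The space $\tM$ is Gromov hyperbolic \cite{Ru}, that is,
\begin{equation}\label{eq:thin}
d\big(c_{x,y}(s),c_{x,z}(s)\big)\leqslant C\quad\text{for }0\leqslant s\leqslant\tfrac12\big(d(x,y)+d(x,z)-d(y,z)\big).
\end{equation}

Let $A_v(r)$ be the Jacobi tensor on $v^\perp$ along $c_v$ with $A_v(0)=0$ and $A_v'(0)=\mathrm{Id}$. One has $\|A_v'A_v^{-1}(r)\|\leqslant C$ for $r\geqslant1$ \cite{Eb}. Moreover, for $r\geqslant1$ and $0\leqslant s\leqslant r$,
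\begin{equation}\label{eq:jacobi}
|A_v(s)w|\leqslant Ce^{-\kappa(r-s)}|A_v(r)w|,\qquad|A_v(r)w|\geqslant ce^{\kappa r}|w| .
\end{equation}
Indeed, let $\zeta$ be the vertical vector corresponding to $w$. By transversality, its unstable component satisfies $|\zeta_u|\asymp|\zeta|$, so $|\dd\phi_r\zeta|\asymp|\dd\phi_r\zeta_u|$ for $r\geqslant0$. On the other hand $\dd\phi_r\zeta=(A_v(r)w,A_v'(r)w)$ has norm comparable to $|A_v(r)w|$ for $r\geqslant1$.

For $y=c_v(r)$ with $v\in S_x\tM$, put $J(x,y)=|\mathbb S^{n-1}|\det A_v(r)$. This function is symmetric and $\Gamma$-invariant, and
\begin{equation}\label{eq:polar}
\dd y=J(x,y)\,\dd r\,\dd\nu_x(v).
\end{equation}
We modify $J$ on $\{d<1\}$ so that it becomes smooth and positive, keeping it symmetric and invariant. Then \eqref{eq:polar} holds for $r\geqslant1$, and holds as an upper bound, up to a constant, for $r<1$. We have $J_t(v)=J(x,c_v(t))$ for $t\geqslant1$, and $ce^{\kappa d}\leqslant J\leqslant Ce^{Cd}$.

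\subsection{Geometry of large spheres}

The next lemma is the version for spheres of the uniform smoothness along weak stable leaves used in \cite{CGLT}. We set $\beta=\kappa/2$.

\begin{lem}\label{lem:deriv}
On $\{d(x,y)\geqslant1\}$, for every $k\geqslant1$,
\[
|\nabla_y^kd|+|\nabla_y^k\log J|\leqslant C_k,\qquad
|\nabla_x\nabla_y^kd|+|\nabla_x\nabla_y^k\log J|\leqslant C_ke^{-\beta d}.
\]
\end{lem}

\begin{proof}
All these derivatives are bounded on $\{1\leqslant d\leqslant2\}$ by cocompactness. Fix $x$, and let $r=d(x,\cdot)$ and $Z=\nabla r$. Let $b\in\{0,\beta\}$, and let $S$ be a covariant tensor field of order at least one on $\{r\geqslant1\}$ which is bounded on $\{r=1\}$. We claim that
\begin{equation}\label{eq:transport}
|\mathcal L_ZS|+|S(Z,\dots,Z)|=O(e^{-br})\quad\Longrightarrow\quad|S|=O(e^{-br}).
\end{equation}
Let $\Theta_s$ be the flow of $Z$. At a point at distance $r$ from $x$,
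\[
S=\Theta_{1-r}^*S+\int_0^{r-1}\Theta_{-s}^*\mathcal L_ZS\,\dd s .
\]
By \eqref{eq:jacobi}, $\dd\Theta_{-s}$ preserves $Z$ and contracts $Z^\perp$ by $Ce^{-\kappa s}$. Evaluating on vectors of which at least one is in $Z^\perp$ gives \eqref{eq:transport}, since $b<\kappa$.

The Hessian $\nabla^2r$ is bounded because $A_v'A_v^{-1}$ is. For $k\geqslant3$, differentiate $|\nabla r|^2=1$ $k$ times. The terms containing $\nabla^{k+1}r$ or $\nabla^kr$ add up to $2\mathcal L_Z\nabla^kr$, modulo commutators. Hence $\mathcal L_Z\nabla^kr$ is a polynomial in the $\nabla^ir$, $1\leqslant i<k$, and in the derivatives of the curvature. Also $\nabla^kr(Z,\dots,Z)=0$. By \eqref{eq:transport} and induction, all the $\nabla^kr$ are bounded.

Next, suppose that $Zu=F$, where $\nabla^iF=O(e^{-br})$ for all $i\geqslant0$, and that $u$ has bounded derivatives near $\{r=1\}$. Then $\nabla^ku(Z,\dots,Z)=Z^{k-1}F$, and $\mathcal L_Z\nabla^ku-\nabla^kF$ is a combination of the $\nabla^iu$, $1\leqslant i<k$, with bounded coefficients. By induction, $\nabla^ku=O(e^{-br})$ for all $k\geqslant1$. Let $\partial$ be the derivative in $x$ along a unit vector. We apply this successively to
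\[
Z\log J=\Delta r,\qquad Z(\partial r)=0,\qquad Z(\partial\log J)=\Delta(\partial r)-\langle\nabla\partial r,\nabla\log J\rangle,
\]
with $b=0$ for the first equation and $b=\beta$ for the other two.
\end{proof}

In particular $\log J$ is Lipschitz in each variable, a fact we use constantly. We record four more consequences.

If $z$ is within distance $R$ of the segment $[x,y]$, then
\begin{gather}
J(x,y)\asymp J(x,z)J(z,y),\label{eq:mult}\\
\big|\nabla_y\big(d(x,y)-d(z,y)\big)\big|+\Big|\nabla_y\log\frac{J(x,y)}{J(z,y)}\Big|\leqslant Ce^{-\beta d(z,y)},\label{eq:ratio}
\end{gather}
with constants depending on $R$. To see this, move $z$ onto the segment and integrate the mixed derivatives along $[x,z]$. This gives \eqref{eq:ratio}, and a second integration along $[z,y]$ gives \eqref{eq:mult}.

By \eqref{eq:polar}, for any $1$-separated set $\mathcal Z\subset\tM$ and any $l\geqslant0$,
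\begin{equation}\label{eq:shell}
\int_{|d(x,y)-l|\leqslant1}\frac{\dd y}{J(x,y)}+\sum_{z\in\mathcal Z,\ |d(x,z)-l|\leqslant1}\frac1{J(x,z)}\leqslant C .
\end{equation}
The same holds for any other fixed separation or thickness, and in particular for orbits of $\Gamma$.

Finally, by \eqref{eq:jacobi}, if $d(x,y)\geqslant\max(s,1)$ then
\begin{equation}\label{eq:foot}
|\nabla_yc_{x,y}(s)|\leqslant Ce^{-\kappa(d(x,y)-s)} .
\end{equation}

\subsection{Limit theorems}\label{ss:limit}

Let $\psi(v)$ be the limit as $s\to\infty$ of $\Delta_yd(c_v(-s),y)$ at $y=\pi(v)$. This is the trace of the unstable solution of the Riccati equation. It is H\"older continuous, $\mathrm L$ is the equilibrium state of $-\psi$, and $\int\psi\,\dd\mathrm L=h$ by Pesin's formula. Since $\partial_r\log J=\Delta_yd$, Lemma \ref{lem:deriv} gives
\begin{equation}\label{eq:birkhoff}
\log J_t=\int_0^t\psi\circ\phi_s\,\dd s+O(1),\qquad t\geqslant1 .
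\end{equation}
Write $\Sigma_t=\int_0^t\psi\circ\phi_s\,\dd s-ht$. We use the following classical results.
\begin{itemize}
\item \emph{Exponential mixing} \cite{Li}: for $f_1,f_2\in C^1(SM)$ and $t\geqslant0$,
\[
\Big|\int f_1\,(f_2\circ\phi_t)\,\dd\mathrm L-\int f_1\,\dd\mathrm L\int f_2\,\dd\mathrm L\Big|\leqslant Ce^{-ct}\|f_1\|_{C^1}\|f_2\|_{C^1}.
\]
\item \emph{Large deviations} \cite{Ki}: for $\eta>0$, $\mathrm L\{|\Sigma_t|\geqslant\eta t\}\leqslant C_\eta e^{-c_\eta t}$.
\item \emph{Central limit theorem} \cite{Ra}: $\Sigma_t/\sqrt t$ converges in law to a centred Gaussian of variance $\sigma^2\geqslant0$. This holds under $\mathrm L$, hence under any probability measure absolutely continuous with respect to $\mathrm L$ \cite{Ea}.
\item One has $\sigma=0$ if and only if $\psi-h$ is the derivative along the flow of a continuous function, if and only if $\mathrm L$ has maximal entropy \cite{Ra,PP}.
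\end{itemize}

\begin{lem}\label{lem:limit}
For $\eta>0$ there are $C_\eta,c_\eta>0$ such that for all $x$ and $t\geqslant1$,
\begin{equation}\label{eq:LD}
\nu_x\{|\log J_t-ht|\geqslant\eta t\}\leqslant C_\eta e^{-c_\eta t}.
\end{equation}
For every $x$, under $\nu_x$, $(\log J_t-ht)/\sqrt t$ converges in law to a centred Gaussian of variance $\sigma^2$.
\end{lem}

\begin{proof}
We may take $t\geqslant4$. Let $a$ be a smooth probability density supported in $[-2,2]$ and positive on $(-2,2)$. Consider the probability measures
\[
m_x=a(d(x,y)-t)J(x,y)^{-1}\dd y,
\]
and let $m_{x,r}$ be the average of $m_{x'}$ over $x'\in B(x,r)$, for $r\leqslant1/2$. Up to a bounded error, $\log J(x,y)$ has under $m_x$ the law of $\log J_t$ under $\nu_x$. Up to a bounded error, it has under $m_{x,r}$ the law of $ht+\Sigma_t$ under a measure whose density with respect to $\mathrm L$ is bounded by $Cr^{-n}$ and independent of $t$.

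On $\{|d(x,y)-t|\leqslant1\}$ we have $m_x\leqslant Cm_{x,1/2}$, and the direction of $y$ still has law $\nu_x$ after conditioning $m_x$ on this set. This gives \eqref{eq:LD}. Moreover $\|m_x-m_{x,r}\|_{\rm TV}\leqslant Cr$ uniformly in $t$. The second assertion follows by letting $t\to\infty$ and then $r\to0$.
\end{proof}

\section{Properties of the averaging operators}\label{sec:avg}

Let $M'=\Gamma'\backslash\tM$ be a finite cover. For $F\in L^1(\tM)$ and $a\in L^1(\R)$, define
\[
\overline F=\sum_{\gamma\in\Gamma'}F\circ\gamma,\qquad
\Def(F)=\int_{M'}\big(|M'|^{-1}-\overline F\big)_+,\qquad
F^x_a(y)=\frac{a(d(x,y))}{J(x,y)} .
\]
The functional $\Def$ is non-increasing, and $1$-Lipschitz for the $L^1$ norm. If $F$ is a probability density, $\Def(F)$ is the total variation distance between $\overline F$ and the uniform law. We always have $\|F_a^x\|_{L^1}\leqslant C\|a\|_{L^1}$. If $a$ is supported in $[1,\infty)$, then $\overline{F^x_a}(y)$ is the kernel of the operator \eqref{eq:Ra} on $M'$, where $\pi_*$ denotes the average over the fibres.

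\subsection{The law of the geodesic path}

Let $\omega_n$ be the volume of the Euclidean unit ball, and put
\[
\varrho(u)=\frac{\omega_{n-1}}{\omega_n}(1-u^2)_+^{\frac{n-1}2},\qquad
a_{t,\eps}(r)=\frac1\eps\,\varrho\Big(\frac{r-t}\eps\Big),\qquad F^x_{t,\eps}=F^x_{a_{t,\eps}} .
\]
The function $\varrho$ is an absolutely continuous probability density. We lift $x$ to $\tM$, and denote by $\widetilde Y_t$ the lift of the path which starts in $B(x,\eps)$.

\begin{lem}\label{lem:ball}
For $t\geqslant3$, the law of $\widetilde Y_t$ has a density $f$ with $\|f-F^x_{t,\eps}\|_{L^1(\tM)}\leqslant C\eps^{1/2}$.
\end{lem}

\begin{proof}
Let $B=B(x,\eps)$. The Liouville measure is invariant under the flow and under $v\mapsto-v$. Hence
\[
f(y)=\frac{\nu_y\{w:c_w(t)\in B\}}{|B|}=\frac1{|B|}\int_{S(y,t)\cap B}\frac{\dd A(x')}{J(x',y)},
\]
where $\dd A$ is the area measure. This vanishes unless $u=(d(x,y)-t)/\eps$ lies in $[-1,1]$.

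In the coordinates $x'=\exp_x(\eps z)$, $|z|\leqslant2$, the function $(d(x',y)-d(x,y))/\eps$ is within $C\eps$ in $C^1$ of a linear form of norm one, by Lemma \ref{lem:deriv}. So $S(y,t)\cap B$ has area
\[
\eps^{n-1}\big(\omega_{n-1}(1-u^2)^{\frac{n-1}2}+O(\eps^{1/2})\big).
\]
Since $J(x',y)=(1+O(\eps))J(x,y)$ and $|B|=(1+O(\eps))\omega_n\eps^n$, we obtain
\[
|f-F^x_{t,\eps}|\leqslant C\eps^{-1/2}J(x,y)^{-1}\1_{|u|\leqslant1}.
\]
It remains to integrate using \eqref{eq:polar}.
\end{proof}

\subsection{Weights of fixed width on the base}

\begin{lem}\label{lem:base}
Take $M'=M$. If $a\in W^{1,1}(\R)$ is a probability density supported in $[t,\infty)$, with $t\geqslant2$, then
\[
\big\|\overline{F^x_a}-|M|^{-1}\big\|_{L^1(M)}\leqslant C\big(1+\|a'\|_{L^1}\big)e^{-ct}.
\]
\end{lem}

\begin{proof}
Let $P$ be the operator \eqref{eq:Ra} and $P(x,y)=\overline{F_a^x}(y)$ its kernel. By Lemma \ref{lem:deriv},
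\[
\int_M\big(|\nabla_xP|+|\nabla_yP|\big)\dd y\leqslant C(1+\|a'\|_{L^1}).
\]
Let $H=e^{r^2\Delta}$ be the heat operator, with $0<r\leqslant1$. Its kernel has $C^1$ norm at most $Cr^{-n-1}$. It satisfies $\int H(x,x')d(x,x')\dd x'\leqslant Cr$ and $\|Hu-u\|_{L^1}\leqslant Cr\|\nabla u\|_{L^1}$. Therefore
\[
\|(P-HPH)(x,\cdot)\|_{L^1}\leqslant Cr(1+\|a'\|_{L^1}).
\]
On the other hand, by exponential mixing,
\begin{align*}
HPH(x,y)&=|M|\int a(s)\int_{SM}H(x,\pi v)H(y,\pi\phi_sv)\,\dd\mathrm L(v)\,\dd s\\
&=|M|^{-1}+O(r^{-2n-2}e^{-ct}).
\end{align*}
We conclude by taking $r=e^{-c't}$ with $c'$ small.
\end{proof}

\subsection{Weights of fixed width on large covers}

\begin{prop}\label{prop:covers}
Assume \eqref{eq:strong}. Let $a\in L^1(\R)$ be a probability density, and let $t_j$ satisfy $\liminf ht_j/\log N_j>1$. Then, for $M'=M_j$,
\[
\sup_x\big\|\overline{F^x_{a(\cdot-t_j)}}-|M_j|^{-1}\big\|_{L^1(M_j)}\to0 .
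\]
\end{prop}

The geodesic path is not a Markov process on $M_j$, so \eqref{eq:strong} cannot be iterated directly. We iterate a transfer operator instead. From now on we often drop the index $j$.

\subsubsection{A transfer operator}

Let $p\in(1,2)$ and $\vartheta=1-1/p$. Consider continuous maps $\Psi:\tM\times\tM\to V_j$ which are locally Lipschitz in the second variable and satisfy $\Psi(\gamma q,\gamma y)=\rho(\gamma)\Psi(q,y)$ for $\gamma\in\Gamma$. With $|\cdot|_p$ the $\ell^p$ norm, set
\[
\|\Psi\|_0=\sup|\Psi(q,y)|_p,\qquad\|\Psi\|_1=\operatorname{ess\,sup}e^{\beta d(q,y)}|\nabla_y\Psi(q,y)|_p .
\]
Fix a smooth $\Gamma$-invariant function $\chi(q,q')\geqslant0$, supported in $\{d\leqslant1\}$, with $\int\chi(q,q')\dd q=1$. Fix a smooth $\zeta:\R\to[0,1]$ equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. For $T\geqslant2$ and $\xi\in\R$, put
\begin{gather*}
\mu_\xi(q,y)=\frac{e^{i\xi d(q,y)}}{J(q,y)},\qquad Q(o,q,y)=\zeta\big(d(o,y)-T\big)\,\chi\big(q,c_{o,y}(T)\big),\\
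\Lop_\xi\Psi(q,y)=\int_{\tM}Q(o,q,y)\frac{\mu_\xi(o,y)}{\mu_\xi(q,y)}\Psi(o,y)\,\dd o .
\end{gather*}

\begin{lem}\label{lem:contract}
Let $\Xi>0$ and $0<\eta<h/3$. There is $p\in(1,2)$ with the following property. For every large enough $T$, there are $\lambda\in(0,1)$ and $j_0$ such that for $j\geqslant j_0$ and $|\xi|\leqslant\Xi$, the operator $\Lop_\xi$ has norm at most $e^{-(h-3\eta)\vartheta T}$ with respect to $\|\cdot\|_0+\lambda\|\cdot\|_1$.
\end{lem}

\begin{proof}
Here $C$ may depend on $\Xi$ and $\eta$, but not on $p$, $T$ or $j$. Let $k(o,q,y)$ be the kernel of $\Lop_\xi$. On its support, $q$ is within distance $1$ of $c_{o,y}(T)\in[o,y]$. By \eqref{eq:mult}, \eqref{eq:ratio} and \eqref{eq:foot},
\begin{equation}\label{eq:kbound}
|k|+e^{\beta d(q,y)}|\nabla_yk|\leqslant CJ(o,q)^{-1}\1_{|d(o,q)-T|\leqslant1}.
\end{equation}
Since $d(o,y)\geqslant T+d(q,y)-1$ on the support, \eqref{eq:shell} gives
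\begin{equation}\label{eq:LY}
\|\Lop_\xi\Psi\|_1\leqslant C\|\Psi\|_0+Ce^{-\beta T}\|\Psi\|_1 .
\end{equation}

To bound $\|\Lop_\xi\Psi\|_0$, let $\mathcal F$ be a bounded fundamental domain for $\Gamma$. We may assume that $q\in\mathcal F$. Then
\[
\Lop_\xi\Psi(q,y)=\int_{\mathcal F}\sum_{\gamma\in\Gamma}k_\gamma\,\rho(\gamma)\Psi(o,\gamma^{-1}y)\,\dd o,\qquad k_\gamma=k(\gamma o,q,y).
\]
Fix $o\in\mathcal F$. We have $\sum|k_\gamma|\leqslant C$. By \eqref{eq:kbound} and \eqref{eq:LD}, the elements $\gamma$ with $J(\gamma o,q)<e^{(h-\eta)T}$ contribute at most $Ce^{-c_1T}\|\Psi\|_0$, for some $c_1=c_1(\eta)>0$. We discard them.

Let $R\in(0,T]$, and let $(y_i)_{i\in I}$ be a maximal $1$-separated subset of the sphere $S(o,R)$. Then $\#I\leqslant Ce^{C_1R}$, where $C_1$ depends only on $M$. Assign to each remaining $\gamma$ with $k_\gamma\neq0$ an index $i$ such that $d(c_{o,\gamma^{-1}y}(R),y_i)\leqslant1$. Integrating the gradient of $\Psi(o,\cdot)$ along the ray, then over a distance at most $1$, we get
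\[
|\Psi(o,\gamma^{-1}y)-\Psi(o,y_i)|_p\leqslant Ce^{-\beta R}\|\Psi\|_1 .
\]
Up to this error, it remains to bound $\sum_i\rho(z_i)\Psi(o,y_i)$. Here $z_i\in\C[\Gamma]$ is the sum of the $k_\gamma\gamma$ assigned to $i$, so that
\[
\sum_i\|z_i\|_{\ell^1}\leqslant C,\qquad\sum_i\|z_i\|_{\ell^2}^2\leqslant Ce^{-(h-\eta)T}.
\]

The $z_i$ belong to the finite dimensional space of elements supported in a fixed ball of $\Gamma$ of radius $CT$. On this space, the rapid decay property of hyperbolic groups \cite{Jo,Ha} reads $\|\rho_{\rm reg}(z)\|\leqslant CT^C\|z\|_{\ell^2}$. The seminorms in \eqref{eq:strong} are bounded by $\|z\|_{\ell^1}$, so \eqref{eq:strong} is uniform on the unit sphere of this space. Let $\Pi$ be the orthogonal projection onto $V_j$. For $j\geqslant j_0(T)$ we obtain
\[
\|\rho(z)\Pi\|_{\ell^2\to\ell^2}\leqslant CT^C\|z\|_{\ell^2},\qquad\|\rho(z)\Pi\|_{\ell^1\to\ell^1}\leqslant2\|z\|_{\ell^1}.
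\]
By the Riesz--Thorin theorem and H\"older's inequality,
\[
\sum_i\|\rho(z_i)\Pi\|_{\ell^p\to\ell^p}\leqslant CT^C\sum_i\|z_i\|_{\ell^1}^{1-2\vartheta}\|z_i\|_{\ell^2}^{2\vartheta}\leqslant CT^C(\#I)^\vartheta e^{-(h-\eta)\vartheta T}.
\]
Altogether,
\begin{equation}\label{eq:weak}
\|\Lop_\xi\Psi\|_0\leqslant C\big(T^Ce^{C_1\vartheta R-(h-\eta)\vartheta T}+e^{-c_1T}\big)\|\Psi\|_0+Ce^{-\beta R}\|\Psi\|_1 .
\end{equation}

Take $R=2h\vartheta T/\beta$, with $\vartheta$ so small that $R\leqslant T$, $C_1R\leqslant\eta T/2$ and $h\vartheta\leqslant c_1$. Put $\lambda=e^{-(h-2\eta)\vartheta T}$. Then $e^{-\beta R}\leqslant\lambda^2$ and $e^{-\beta T}\leqslant\lambda$. For $T$ large, \eqref{eq:LY} and \eqref{eq:weak} give
\[
\|\Lop_\xi\Psi\|_0+\lambda\|\Lop_\xi\Psi\|_1\leqslant C\lambda\big(\|\Psi\|_0+\lambda\|\Psi\|_1\big).
\]
Finally $C\leqslant e^{\eta\vartheta T}$ for $T$ large.
\end{proof}

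\subsubsection{Proof of Proposition \ref{prop:covers}}

Let $e_0\in\C^{\Gamma/\Gamma_j}$ be the indicator of the trivial coset. For $F\in L^1(\tM)$, the components of the vector $\sum_{\gamma\in\Gamma}F(\gamma^{-1}y)\rho(\gamma)e_0$ are the values of $\overline F$ at the $N$ points of $M_j$ lying above the projection of $y$ to $M$. Write $e_0=N^{-1}\1+e$, where $e\in V_j$ and $|e|_p\leqslant|e|_1\leqslant2$. The norm to be estimated is at most the analogous norm on $M$, plus
\[
\mathcal E=\int_{\mathcal F}\Big|\sum_{\gamma\in\Gamma}\frac{a(d(\gamma x,y)-t)}{J(\gamma x,y)}\rho(\gamma)e\Big|_1\dd y .
\]
The norm on $M$ tends to $0$ by Lemma \ref{lem:base}, after approximating $a$ in $L^1$ by smooth compactly supported densities. Since $\mathcal E\leqslant C\|a\|_{L^1}$, it suffices to prove that $\mathcal E\to0$ when $a$ is a Schwartz function whose Fourier transform is supported in some interval $[-\Xi,\Xi]$.

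Choose $\eta>0$ small and then $T$ large, so that Lemma \ref{lem:contract} applies and
\begin{equation}\label{eq:choice}
(h-3\eta)(1-\eta)\frac T{T+1}\liminf\frac{t_j}{\log N_j}>1 .
\end{equation}
Constants may now depend on all these choices.

Given $x$ and $y$, consider the following Markov chain. The point $q_0$ has density $\chi(\cdot,x)$. At $q_l$ the chain stops with probability $1-\zeta(d(q_l,y)-T)$. Otherwise it jumps to a point $q_{l+1}$ with density $\chi(\cdot,c_{q_l,y}(T))$. Each jump decreases the distance to $y$ by an amount in $[T-1,T+1]$. Let $P_l(x,y)$ be the probability of stopping at $q_l$. Then $\sum_lP_l=1$, and $P_l(x,y)=0$ if $d(x,y)>(l+1)(T+1)+3$.

Define
\[
\Psi_\xi(q,y)=\sum_{\gamma\in\Gamma}\chi(q,\gamma x)\frac{\mu_\xi(\gamma x,y)}{\mu_\xi(q,y)}\rho(\gamma)e .
\]
By \eqref{eq:ratio}, $\|\Psi_\xi\|_0+\|\Psi_\xi\|_1\leqslant C$ for $|\xi|\leqslant\Xi$. The ratios of the $\mu_\xi$ telescope along the chain, so
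\begin{multline*}
\sum_{\gamma\in\Gamma}P_l(\gamma x,y)\mu_\xi(\gamma x,y)\rho(\gamma)e\\
=\int\big(1-\zeta(d(q,y)-T)\big)\mu_\xi(q,y)\,\Lop_\xi^l\Psi_\xi(q,y)\,\dd q .
\end{multline*}
By Lemma \ref{lem:contract}, this vector has $\ell^p$ norm at most $Ce^{-(h-3\eta)\vartheta Tl}$. Its $\ell^1$ norm is at most $N^\vartheta$ times larger.

Insert $\sum_lP_l=1$ in $\mathcal E$, and let $l_0=\lfloor(1-\eta)t/(T+1)\rfloor$. The terms $l<l_0$ only involve distances at most $(1-\eta)t+3$, and we bound them by the triangle inequality. For $l\geqslant l_0$ we write $a$ as the inverse Fourier transform of $\hat a$. This yields
\[
\mathcal E\leqslant C\int_{-\infty}^{3-\eta t}|a|+C\|\hat a\|_{L^1}\big(Ne^{-(h-3\eta)Tl_0}\big)^\vartheta,
\]
which tends to $0$ uniformly in $x$ by \eqref{eq:choice}.\qed

\section{Cutoff for geodesic paths}\label{sec:cutoff}

\subsection{The fundamental estimate}

By Lemma \ref{lem:ball}, we have to understand weights of width $\eps$. The results of \S\ref{sec:avg} only cover much larger widths, and the next proposition bridges the gap. For $x\in\tM$ and $s\geqslant0$, let
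\[
\Nn_s(z)=\sum_{\gamma\in\Gamma'}\frac{e^{-|d(\gamma x,z)-s|}}{J(\gamma x,z)} .
\]
This function on $M'$ measures how crowded the neighbourhood of $z$ is at time $s$. By \eqref{eq:shell} it is bounded, and $\log\Nn_s$ is Lipschitz, with constants depending only on $M$.

\begin{prop}\label{prop:fund}
There are $C,c>0$, depending only on $M$, with the following property. Let $M'$ be any finite cover, $x\in\tM$, $t\geqslant3$, $0\leqslant s\leqslant t-2$, $0<\eps\leqslant\delta\leqslant1$ and $J_0,\Lambda>0$. Then
\begin{align*}
\Def(F^x_{t,\eps})\leqslant{}&\Def(F^x_{t,\delta})+\nu_x\big\{J(c_v(s),c_v(t))\leqslant CJ_0\big\}+\nu_x\big\{\Nn_s(c_v(s))\geqslant\Lambda/2\big\}\\
&+C\big(\Lambda|M'|\big)^{1/2}\Big(\frac1{\eps J_0}+\delta^c\Big)^{1/2}.
\end{align*}
\end{prop}

The proof is given in \S\ref{sec:proof}.

Lower bounds are elementary. The point $\widetilde Y_t$ always satisfies $|d(x,\widetilde Y_t)-t|\leqslant\eps$. By \eqref{eq:polar}, the part of this shell where $J(x,\cdot)\leqslant J_1$ has volume at most $C\eps J_1$, and so does its projection to $M'$. Hence, for all $t\geqslant0$ and $J_1>0$,
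\begin{equation}\label{eq:lower}
\tv(t)\geqslant\PP\big(J(x,\widetilde Y_t)\leqslant J_1\big)-C\eps J_1/|M'| .
\end{equation}

\subsection{Proof of the cutoff theorems}

\subsubsection{A fixed manifold}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
By Lemma \ref{lem:ball}, the probability in \eqref{eq:lower} is at least $\nu_x\{J_t\leqslant J_1/C\}-C\eps^{1/2}$. Taking $J_1=Ce^{-K}/\eps$ gives the lower bound.

For the upper bound, Lemma \ref{lem:ball} gives $\tv(t)\leqslant\Def(F^x_{t,\eps})+C\eps^{1/2}$. Lemma \ref{lem:base} gives $\Def(F^x_{t,\delta})\leqslant C\delta^{-1}e^{-c_0t}$ for all $\delta\leqslant1$ and some $c_0>0$. If $\eps\geqslant e^{-c_0t/2}$, we take $\delta=\eps$ and we are done. Otherwise we apply Proposition \ref{prop:fund} with
\[
\delta=e^{-c_0t/2},\qquad s=0,\qquad J_0=e^K/(C\eps),
\]
and with $\Lambda$ a constant larger than $2\sup\Nn_0$. The event involving $\Nn_0$ is then empty, and the bound follows.
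\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:fixed} with $K=L^{1/4}$ and $t\asymp L$. We get
\[
\nu_x\{\log J_t\leqslant L-L^{1/4}\}-o(1)\leqslant\tv(t)\leqslant\nu_x\{\log J_t\leqslant L+L^{1/4}\}+o(1).
\]
Item (i) now follows from \eqref{eq:LD}. In (ii) we have $\sigma>0$, and at the indicated time $(L\pm L^{1/4}-ht)/(\sigma\sqrt t)\to-s$. So the central limit theorem of Lemma \ref{lem:limit} applies.

In (iii), \eqref{eq:birkhoff} gives $\log J_t=ht+O(1)$. We use Theorem \ref{thm:fixed} with $K=hs-C$. For $C$ large, the probability in the lower bound equals $1$ at time $L/h-s$, and the one in the upper bound equals $0$ at time $L/h+s$.
\end{proof}

\subsubsection{Large covers}

\begin{proof}[Proof of Theorem \ref{thm:covers}]
It suffices to consider arbitrary sequences $x_j,\eps_j,t_j$. We show that $\tv(t)\to1$ if $t\leqslant(1-\eta)t_*$, and that $\tv(t)\to0$ if $t\geqslant(1+\eta)t_*$.

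In the first case, let $t'=(1-\eta)t_*$, which tends to infinity. By \eqref{eq:mult} and $J\geqslant c$, we have $J(x,\widetilde Y_t)\leqslant CJ_{t'}(v)$, where $v$ is the initial vector. By \eqref{eq:LD}, this is at most $J_1=(N/\eps)^{1-\eta/2}$ with probability tending to $1$. Since $|M_j|=N|M|$, \eqref{eq:lower} gives $\tv(t)\to1$.

In the second case, fix a small $\delta>0$. The uniform law on $B(x,\eps)$ is within $C\delta$, in total variation, of the average over $x'\in B(x,\eps)$ of the uniform laws on $B(x',\delta\eps)$. By Lemma \ref{lem:ball},
\[
\tv(t)\leqslant\sup_{x'}\Def(F^{x'}_{t,\delta\eps})+C\delta^{1/2}.
\]
We apply Proposition \ref{prop:fund} at $x'$, with $\delta\eps$ in place of $\eps$, and with
\[
s=\frac{1+\eta/3}h\log N,\qquad J_0=\exp\frac{h(t-s)}{1+\eta},\qquad\Lambda=\frac{8e^{C_2}}{|M_j|},
\]
where $C_2$ bounds the Lipschitz constant of $\log\Nn_s$. All the limits below are uniform in $x'$.

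We have $\Def(F^{x'}_{t,\delta})\to0$ by Proposition \ref{prop:covers}. Also $\eps J_0\geqslant N^{2\eta/(3+3\eta)}\to\infty$.

Next, $t-s\geqslant c_\eta t$ and $s\to\infty$. By \eqref{eq:mult}, and \eqref{eq:LD} at times $s$ and $t$, the ratio $\log J(c_v(s),c_v(t))/(t-s)$ tends to $h$ in probability. So the first probability in Proposition \ref{prop:fund} tends to $0$.

Finally, Proposition \ref{prop:covers} with $a(r)=\frac12e^{-|r|}$ shows that $\|\Nn_s-2/|M_j|\|_{L^1(M_j)}\to0$. If $\Nn_s(c_v(s))\geqslant\Lambda/2$, then $\Nn_s\geqslant4/|M_j|$ along $c_v([s,s+1])$. By \eqref{eq:polar}, the second probability is therefore at most
\[
C\int_{\{\Nn_s\geqslant4/|M_j|\}}\Nn_s\leqslant2C\big\|\Nn_s-2/|M_j|\big\|_{L^1(M_j)}\to0 .
\]
Thus $\limsup\tv(t)\leqslant C\delta^c$ for some $c>0$, and we let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:random}]
The surface has genus at least two. Magee, Puder and van Handel \cite{MPH} proved that for each $z\in\C[\Gamma]$, the norm of $z$ in the random permutation representation, restricted to vectors of zero sum, converges in probability to $\|\rho_{\rm reg}(z)\|$. Every sequence of degrees therefore has a subsequence along which \eqref{eq:strong} holds almost surely for a countable dense set of $z$, hence for all $z$.

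Since $\Gamma$ is not amenable, the average of a symmetric generating set has norm less than $1$ in $\rho_{\rm reg}$. So the covers in this subsequence are eventually connected, and Theorem \ref{thm:covers} applies to them. As the initial sequence was arbitrary, the probability of the conclusion tends to $1$.
\end{proof}

\section{Proof of the fundamental estimate}\label{sec:proof}

\subsection{Structure of the argument}

We keep the notation of Proposition \ref{prop:fund}. We first remove the trajectories which expand too little or which cross a crowded region. Let $\chi_0:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. On the shell $\{|d(x,y)-t|\leqslant1\}$, put
\[
q(y)=c_{x,y}(s),\qquad w(y)=\chi_0\Big(\frac{J_0}{J(q(y),y)}\Big)\,\chi_0\Big(\frac{\Nn_s(q(y))}\Lambda\Big).
\]
By \eqref{eq:foot}, $|\nabla w|\leqslant C$. The integral $\int(1-w)F^x_{t,\delta}$ is bounded by the sum of the two probabilities in Proposition \ref{prop:fund}. Let $a=a_{t,\eps}-a_{t,\delta}$. Since $\Def$ is non-increasing and $1$-Lipschitz in $\overline F$,
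\[
\Def(F^x_{t,\eps})\leqslant\Def(wF^x_{t,\eps})\leqslant\Def(F^x_{t,\delta})+\int(1-w)F^x_{t,\delta}+\big\|\overline{wF^x_a}\big\|_{L^1(M')}.
\]

Next we localize the direction of arrival. Fix a finite smooth partition of unity $(\chi_i)$ on $SM$ such that two vectors in the same fibre and in the support of the same $\chi_i$ make an angle at most $\pi/2$. Let
\[
w_i(y)=w(y)\chi_i(\nabla_yd(x,y)),\qquad G=w_iF^x_a .
\]
By Lemma \ref{lem:deriv} we still have $|\nabla w_i|\leqslant C$. By the triangle and Cauchy--Schwarz inequalities, Proposition \ref{prop:fund} reduces to the bound
\begin{equation}\label{eq:goal}
\|\overline G\|^2_{L^2(M')}=\sum_{\gamma\in\Gamma'}I_\gamma\leqslant C\Lambda\Big(\frac1{\eps J_0}+\delta^c\Big),\qquad I_\gamma=\int_{\tM}G(y)G(\gamma^{-1}y)\,\dd y .
\end{equation}
The only properties of $a$ that we need are that it is supported in $[t-1,t+1]$ and that
\begin{equation}\label{eq:a}
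\|a\|_{L^\infty}\leqslant C/\eps,\qquad\|a\|_{L^1}\leqslant2,\qquad a=b',\quad\|b\|_{L^1}\leqslant2\delta,
\end{equation}
where $b$ is Lipschitz and supported in the same interval.

Each $I_\gamma$ is an integral over the intersection of two thin shells, centred at $x$ and at $\gamma x$. In \S\ref{ss:trans} we show that when the centres are not too close, the shells cross transversally enough for $I_\gamma$ to be bounded independently of $\eps$. In \S\ref{ss:sum} we sum over $\gamma$.

\subsection{Transversality of large spheres}\label{ss:trans}

Let $x'\in\tM$ satisfy $8\leqslant D:=d(x,x')\leqslant2t+2$. Let $m$ be the midpoint of $[x,x']$, and put $\tau=t-D/2\geqslant-1$. We consider the set
\[
\Omega=\big\{y:\ |d(x,y)-t|\leqslant1,\ |d(x',y)-t|\leqslant1\big\}.
\]
For $y\in\Omega$, let $\theta(y)$ be the angle at $y$ between $[y,x]$ and $[y,x']$. By \eqref{eq:thin}, the point $m$ is at bounded distance from both of these segments. So $d(m,y)=\tau+O(1)$, and by \eqref{eq:mult},
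\begin{equation}\label{eq:tripod}
J(x,y)J(x',y)\asymp J(x,x')J(m,y)^2 .
\end{equation}

\begin{lem}\label{lem:angle}
For $y\in\Omega$, one has $\theta(y)\geqslant c\,e^{(n-2)\kappa\tau}J(m,y)^{-1}\geqslant c\,e^{-C\tau}$.
\end{lem}

\begin{proof}
Let $v,v'\in S_y\tM$ point towards $x$ and $x'$. Put $r=\tau+3$, which lies in $[2,t-1]$. The points $z=c_v(r)$ and $z'=c_{v'}(r)$ are within distance $D/2-2$ of $x$ and $x'$ respectively. Hence $d(z,z')\geqslant4$. Also $d(z,m)\leqslant C$ by \eqref{eq:thin}.

Join $v$ to $v'$ by a unit speed arc $v_u$ of length $\theta(y)$ in $S_y\tM$. The curve $u\mapsto c_{v_u}(r)$ must leave $B(z,1)$. By \eqref{eq:jacobi}, the $n-1$ singular values of $A_{v_u}(r)$ are all at least $ce^{\kappa r}$. As long as the curve stays in $B(z,1)$, its speed is therefore at most
\[
\|A_{v_u}(r)\|\leqslant Ce^{-(n-2)\kappa r}\det A_{v_u}(r)\leqslant Ce^{-(n-2)\kappa\tau}J(m,y).
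\]
This proves the first inequality. The second follows from $J\leqslant Ce^{Cd}$.
\end{proof}

The angle may be exponentially small, and it need not be roughly constant on a unit ball. The bounds on derivatives of high order compensate for this, through the following lemma.

\begin{lem}\label{lem:yomdin}
Let $k\geqslant1$, $f\in C^{k+1}([0,1]^{n-1},\R)$, $0<\theta\leqslant1$ and $u\in L^1(\R)$. Then
\[
\int_{\{|\nabla f|\geqslant\theta\}}|u\circ f|\leqslant C\theta^{-1-1/k}\|u\|_{L^1},
\]
where $C$ depends only on $n$, $k$ and a bound for $\|f\|_{C^{k+1}}$.
\end{lem}

\begin{proof}
At each point of the domain of integration, some partial derivative of $f$ is at least $\theta/\sqrt n$ in absolute value. By Fubini's theorem we may thus assume that $f$ depends on one variable.

Cut $[0,1]$ into $O(\theta^{-1/k})$ intervals, on each of which $f'$ is within $\theta/4$ of a polynomial $P$ of degree less than $k$. In such an interval, the set $\{|P|\geqslant3\theta/4\}$ contains $\{|f'|\geqslant\theta\}$ and is a union of at most $2k$ intervals. On each of these $|f'|\geqslant\theta/2$, so the integral of $|u\circ f|$ is at most $2\theta^{-1}\|u\|_{L^1}$.
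\end{proof}

\begin{lem}\label{lem:sphere}
Let $\Sigma=S(x,r)$ with $|r-t|\leqslant1$, and let $u\in L^1(\R)$ be supported in $[t-1,t+1]$. Then
\[
\int_{\Sigma\cap\Omega\cap\{\theta\leqslant\pi/2\}}\frac{|u(d(x',y))|}{J(x,y)J(x',y)}\,\dd A(y)\leqslant C\,\frac{e^{-\kappa\tau/2}}{J(x,x')}\,\|u\|_{L^1}.
\]
\end{lem}

\begin{proof}
Let $f$ be the restriction of $d(x',\cdot)$ to $\Sigma$, and let $\Sigma_0$ be the domain of integration. On $\Sigma_0$ we have $|\nabla_\Sigma f|=\sin\theta\geqslant2\theta/\pi$. By \eqref{eq:tripod}, it suffices to prove that
\begin{equation}\label{eq:reduced}
\int_{\Sigma_0}|u\circ f|\,J(m,y)^{-2}\,\dd A\leqslant Ce^{-\kappa\tau/2}\|u\|_{L^1}.
\end{equation}

Assume first that $n=2$. The function $f$ is smooth with non-zero derivative except at the two points where the circle $\Sigma$ meets the complete geodesic through $x$ and $x'$. So it takes each value at most twice. Changing variables and using Lemma \ref{lem:angle}, the left-hand side of \eqref{eq:reduced} is at most
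\[
C\|u\|_{L^1}\sup_{\Sigma_0}\frac1{\theta J(m,y)^2}\leqslant C\|u\|_{L^1}\sup_{\Sigma_0}\frac1{J(m,y)}\leqslant Ce^{-\kappa\tau}\|u\|_{L^1}.
\]

Assume now that $n\geqslant3$. Let $(y_l)$ be a maximal $r_0$-separated subset of $\Sigma_0$, where $r_0$ is a small constant. By Lemma \ref{lem:deriv}, each set $\Sigma\cap B(y_l,r_0)$ lies in a chart of $\Sigma$ in which the metric and $f$ satisfy $C^{k+1}$ bounds depending only on $k$ and $M$. By Lemma \ref{lem:angle}, on $\Sigma_0\cap B(y_l,r_0)$ we have
\[
|\nabla_\Sigma f|\geqslant\theta_l:=c\,e^{\kappa\tau}J(m,y_l)^{-1},\qquad\text{and}\qquad\theta_l\geqslant c\,e^{-C\tau}.
\]
By Lemma \ref{lem:yomdin}, this piece contributes to \eqref{eq:reduced} at most
\[
C_k\|u\|_{L^1}J(m,y_l)^{-2}\theta_l^{-1-1/k}\leqslant C_k\|u\|_{L^1}J(m,y_l)^{-1}e^{-\kappa\tau+C\tau/k}.
\]
Fix $k$ with $C/k\leqslant\kappa/2$. Since $d(m,y_l)=\tau+O(1)$, \eqref{eq:shell} gives $\sum_lJ(m,y_l)^{-1}\leqslant C$, and \eqref{eq:reduced} follows.
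\end{proof}

\begin{lem}\label{lem:pair}
Let $\gamma\in\Gamma'$ and $x'=\gamma x$, with $8\leqslant D\leqslant2t+2$. Then
\[
|I_\gamma|\leqslant CJ(x,x')^{-1}\min\big(e^{-\kappa\tau/2},\ \delta e^{C\tau}\big).
\]
\end{lem}

\begin{proof}
On $\Omega$, put
\[
W(y)=\frac{w_i(y)\,w_i(\gamma^{-1}y)}{J(x,y)J(x',y)} .
\]
By the choice of $\chi_i$, this function vanishes where $\theta>\pi/2$. Moreover $|W|+|\nabla W|\leqslant CJ(x,y)^{-1}J(x',y)^{-1}$. With $f=d(x',\cdot)$,
\[
I_\gamma=\int a(r)\int_{S(x,r)}a(f)\,W\,\dd A\,\dd r .
\]
Lemma \ref{lem:sphere} with $u=a$ gives the first bound.

For the second bound, we integrate by parts on $\Sigma=S(x,r)$ along the vector field $U=\nabla_\Sigma f/|\nabla_\Sigma f|^2$. It satisfies $U(b(f))=a(f)$. By Lemmas \ref{lem:deriv} and \ref{lem:angle}, on the support of $W$,
\[
|U|+|\operatorname{div}_\Sigma U|\leqslant C\theta^{-2}\leqslant Ce^{C\tau}.
\]
The field $b(f)WU$, extended by zero, is Lipschitz on the closed manifold $\Sigma$. Hence
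\[
\int_\Sigma a(f)W\,\dd A=-\int_\Sigma b(f)\operatorname{div}_\Sigma(WU)\,\dd A .
\]
We conclude by Lemma \ref{lem:sphere} with $u=b$, together with \eqref{eq:a}.
\end{proof}

\subsection{Summation over the group}\label{ss:sum}

We now prove \eqref{eq:goal}. Write $D_\gamma=d(x,\gamma x)$, and note that $I_\gamma=0$ if $D_\gamma>2t+2$. Suppose that $G(y)G(\gamma^{-1}y)\neq0$, and let $q=c_{x,y}(s)$ and $q'=c_{\gamma x,y}(s)$. Since $\Nn_s$ is $\Gamma'$-invariant, the definition of $w$ gives
\begin{equation}\label{eq:support}
\Nn_s(q)\leqslant\Lambda,\qquad\Nn_s(q')\leqslant\Lambda,\qquad J(q',y)\geqslant J_0 .
\end{equation}

\emph{Short loops: $D_\gamma\leqslant2s+8$.} This case includes $\gamma=1$. By \eqref{eq:thin}, the geodesics from $y$ to $x$ and to $\gamma x$ stay at bounded distance up to time $t-s-5$. Hence $d(q,q')\leqslant C$. It follows that $|d(\gamma x,q)-s|\leqslant C$ and, by \eqref{eq:mult} and \eqref{eq:support}, that $J(\gamma x,y)\geqslant cJ_0\,J(\gamma x,q)$. So for every $y$ with $G(y)\neq0$,
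\[
\sum_{D_\gamma\leqslant2s+8}|G(\gamma^{-1}y)|\leqslant\frac C{\eps J_0}\,\Nn_s(q)\leqslant\frac{C\Lambda}{\eps J_0}.
\]
Since $\|G\|_{L^1}\leqslant2$, these elements contribute at most $C\Lambda/(\eps J_0)$ to \eqref{eq:goal}.

\emph{Long loops: $D_\gamma>2s+8$.} For an integer $l\leqslant2t+2$, let $\mathcal G_l$ be the set of such $\gamma$ with $D_\gamma\in[l,l+1)$ and $I_\gamma\neq0$. For $\gamma\in\mathcal G_l$, put $z_\gamma=c_{\gamma x,x}(s)$ and choose $y$ as above. By \eqref{eq:thin}, $d(z_\gamma,q')\leqslant C$. By \eqref{eq:support}, we therefore have $\Nn_s\leqslant C\Lambda$ on $B(z_\gamma,1)$. On this ball we also have $|d(x,z)-(l-s)|\leqslant2$. By \eqref{eq:mult},
\[
\frac1{J(x,\gamma x)}\leqslant C\int_{B(z_\gamma,1)}\frac1{J(x,z)}\,\frac{e^{-|d(\gamma x,z)-s|}}{J(\gamma x,z)}\,\dd z .
\]
Summing over $\gamma$ and using \eqref{eq:shell},
\[
\sum_{\gamma\in\mathcal G_l}\frac1{J(x,\gamma x)}\leqslant C\int_{|d(x,z)-(l-s)|\leqslant2}\frac{\Nn_s(z)\,\1_{\Nn_s(z)\leqslant C\Lambda}}{J(x,z)}\,\dd z\leqslant C\Lambda .
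\]
By Lemma \ref{lem:pair}, the long loops contribute at most
\[
C\Lambda\sum_{l\leqslant2t+2}\min\big(e^{-\kappa(t-l/2)/2},\ \delta e^{C(t-l/2)}\big)\leqslant C\Lambda\delta^c .
\]
This proves \eqref{eq:goal}, and with it Proposition \ref{prop:fund}.\qed

\begin{thebibliography}{CGLT22}

\bibitem[AD86]{AD} D. Aldous and P. Diaconis, \emph{Shuffling cards and stopping times}, Amer. Math. Monthly 93 (1986).

\bibitem[BS17]{BS} A. Ben-Hamou and J. Salez, \emph{Cutoff for nonbacktracking random walks on sparse random graphs}, Ann. Probab. 45 (2017).

\bibitem[BL22]{BL} C. Bordenave and H. Lacoin, \emph{Cutoff at the entropic time for random walks on covered expander graphs}, J. Inst. Math. Jussieu 21 (2022).

\bibitem[BM25]{BM} C. Bordenave and J. Mathien, \emph{Cutoff for geodesic paths on hyperbolic manifolds}, preprint (2025).

\bibitem[CMN24]{CMN} I. Calder\'on, M. Magee and F. Naud, \emph{Spectral gap for random Schottky surfaces}, preprint (2024).

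\bibitem[CGLT22]{CGLT} Y. Chaubet, Y. Guedes Bonthonneau, T. Lefeuvre and L. Tzou, \emph{Geodesic L\'evy flights and expected stopping time for random searches}, arXiv preprint (2022).

\bibitem[DS81]{DS} P. Diaconis and M. Shahshahani, \emph{Generating a random permutation with random transpositions}, Z. Wahrsch. Verw. Gebiete 57 (1981).

\bibitem[Eag76]{Ea} G. K. Eagleson, \emph{Some simple conditions for limit theorems to be mixing}, Teor. Verojatnost. i Primenen. 21 (1976).

\bibitem[Ebe73]{Eb} P. Eberlein, \emph{When is a geodesic flow of Anosov type? I}, J. Differential Geom. 8 (1973).

\bibitem[GK19]{GK} K. Golubev and A. Kamber, \emph{Cutoff on hyperbolic surfaces}, Geom. Dedicata 203 (2019).

\bibitem[Har88]{Ha} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris S\'er. I 307 (1988).

\bibitem[HMN25]{HMN} W. Hide, J. Moy and F. Naud, \emph{On the spectral gap of negatively curved surface covers}, arXiv:2502.10733.

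\bibitem[Jol90]{Jo} P. Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. 317 (1990).

\bibitem[Kat82]{Ka} A. Katok, \emph{Entropy and closed geodesics}, Ergodic Theory Dynam. Systems 2 (1982).

\bibitem[Kif90]{Ki} Y. Kifer, \emph{Large deviations in dynamical systems and stochastic processes}, Trans. Amer. Math. Soc. 321 (1990).

\bibitem[Kli74]{Kl} W. Klingenberg, \emph{Riemannian manifolds with geodesic flow of Anosov type}, Ann. of Math. 99 (1974).

\bibitem[LL03]{LL} F. Ledrappier and E. Lindenstrauss, \emph{On the projections of measures invariant under the geodesic flow}, Int. Math. Res. Not. (2003).

\bibitem[Liv04]{Li} C. Liverani, \emph{On contact Anosov flows}, Ann. of Math. 159 (2004).

\bibitem[LP16]{LP} E. Lubetzky and Y. Peres, \emph{Cutoff on all Ramanujan graphs}, Geom. Funct. Anal. 26 (2016).

\bibitem[MPH25]{MPH} M. Magee, D. Puder and R. van Handel, \emph{Strong convergence of uniformly random permutation representations of surface groups}, preprint (2025).

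\bibitem[PP90]{PP} W. Parry and M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).

\bibitem[Rat73]{Ra} M. Ratner, \emph{The central limit theorem for geodesic flows on $n$-dimensional manifolds of negative curvature}, Israel J. Math. 16 (1973).

\bibitem[Rug94]{Ru} R. O. Ruggiero, \emph{Expansive dynamics and hyperbolic geometry}, Bol. Soc. Brasil. Mat. 25 (1994).

\bibitem[Tsu01]{Ts} M. Tsujii, \emph{Fat solenoidal attractors}, Nonlinearity 14 (2001).

\bibitem[Yom87]{Yo} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
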